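\documentclass{amsart}
\usepackage{amsfonts,amssymb,enumerate}

\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{remark}{Remark}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\He}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Rf}{\mathcal{S}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tw}{\boldsymbol{\pi}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\pr}{pr}

\begin{document}

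\begin{abstract}
The Schur elements of the Hecke algebra of a complex reflection group $W$ govern its representation theory, and for Weyl groups they give the degrees of the unipotent principal series characters of finite groups of Lie type. They have been calculated one series, or one exceptional group, at a time. We prove a single product formula for all of them. It holds for every $W$, every irreducible character and all parameters, and uses only the character table of $W$ and the eigenvalues of its elements. We first compute the determinant of the contravariant form on each standard module for the rational Cherednik algebra. We then show that a Schur element is assembled from two such determinants, taken in opposite chambers of the parameter space. Consequences include a closed formula for Lusztig's $a$-function with arbitrary weights, an irreducibility criterion for standard modules, and the blocks of the Hecke algebra and of category $\OO$ at every complex parameter. Finally, we prove the conjecture of Chlouveraki and Jacon that the defect is constant on blocks.
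\end{abstract}

\title{A product formula for generic degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction.}

Let $W$ be a finite complex reflection group acting on $\hh=\CC^n$. Its Hecke algebra $\He$ carries a canonical trace $\tau$. For generic parameters $\He$ has one irreducible character $\chi_\lambda$ for each $\lambda \in \Irr W$, and the \emph{Schur elements} $s_\lambda$ are defined by
\begin{equation} \label{schur def}
\tau=\sum_{\lambda \in \Irr W} \frac{\chi_\lambda}{s_\lambda}.
\end{equation}
The ratios $s_{\mathrm{triv}}/s_\lambda$ are the \emph{generic degrees}. When $W$ is the Weyl group of a finite group of Lie type, they specialize to the dimensions of the constituents of the permutation representation on the cosets of a Borel subgroup.

The Schur elements are known through the classification. For Coxeter groups this is work of Steinberg, Hoefsmit, Benson, Surowski, Lusztig, Alvis and others, described in \cite{GePf}. The groups $G(r,1,n)$ are treated in \cite{GIM} and \cite{Mat}, and the exceptional complex groups in \cite{Mal1} and \cite{Mal2}. For Weyl groups with equal parameters Lusztig \cite{Lus} expressed the generic degrees in terms of fake degrees, by means of Fourier matrices which are assigned case by case. The Schur elements always factor into cyclotomic polynomials evaluated at monomials (see \cite{Chl} and \cite{Rou}), but we know of no earlier rule, uniform in $W$ and $\lambda$, which says what the factors are. Our first main result is such a rule. Our second main result describes the blocks of $\He$ by means of the same data.

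The starting point is Griffeth's paper \cite{Gri} on the standard modules $M(\lambda)$ for the rational Cherednik algebra of $G(r,1,n)$. He constructs an orthogonal basis of $M(\lambda)$ and proves a product formula for its norms. He points out that the method has no evident extension to the exceptional groups, and suggests that it complements the Knizhnik--Zamolodchikov functor of \cite{GGOR}. We show that the product of the norms in a given degree can be computed for every $W$, with no basis at all, and that the Knizhnik--Zamolodchikov functor turns this product into the Schur element.

Here are the precise statements. Let $\Rf$ be the set of reflections in $W$ and let $c:\Rf \to \CC$ be invariant under conjugation. It determines a Cherednik algebra with category $\OO_c$ and a Hecke algebra $\He_c$. For a Coxeter group the quadratic relations of $\He_c$ may be written $(T_s-q_s)(T_s+1)=0$ with $q_s=e^{-2\pi i c_s}$; the general case is \eqref{hecke parameters}. Let $N$ be the exponent of $W$ and $\zeta=e^{2\pi i/N}$. For $\lambda,\mu \in \Irr W$ and $k \in \ZZ$ put
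\begin{equation} \label{data}
c_\lambda=\sum_{s \in \Rf} c_s \frac{\lambda(s)}{\lambda(1)}, \qquad Q_\lambda=e^{-2\pi i c_\lambda/N}, \qquad m_k(\lambda,\mu)=\frac{1}{|W|}\sum_{w \in W} \tr(w^k,\hh^*) \lambda(w) \overline{\mu(w)}.
\end{equation}
The numbers $m_k(\lambda,\mu)$ are integers, of either sign.

\begin{theorem} \label{main}
For every complex reflection group $W$ and every $\lambda \in \Irr W$,
\begin{equation*}
s_\lambda=\frac{|W|}{\lambda(1)} \prod_{\mu \in \Irr W} \ \prod_{k=1}^{N-1} \left( \frac{1-\zeta^k Q_\lambda/Q_\mu}{1-\zeta^k} \right)^{m_k(\lambda,\mu) \mu(1)/\lambda(1)}.
\end{equation*}
\end{theorem}

The meaning is that the $\lambda(1)$th powers of the two sides are equal as meromorphic functions of $c$. This determines the entire function $s_\lambda$, whose value at $c=0$ is $|W|/\lambda(1)$.

For a Coxeter group with parameters $q_s=q^{L_s}$, Lusztig's invariant $a_\lambda$ is the order of the pole of $s_\lambda$ at $q=0$. Write $\fix(w)=\dim \hh^w$ and define $L_\lambda$ as in \eqref{data}. Theorem~\ref{main} gives (Corollary~\ref{a function})
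\begin{equation} \label{a formula}
a_\lambda=\frac{1}{\lambda(1)} \sum_{\mu \,:\, L_\mu>L_\lambda} \mu(1) \, (L_\mu-L_\lambda) \, \la \fix \cdot \lambda,\mu \ra .
\end{equation}

For the second result, let $\Gamma_c$ be the directed graph on $\Irr W$ with an edge $\lambda \to \mu$ whenever $k=c_\lambda-c_\mu$ is a positive integer and $m_k(\lambda,\mu) \neq 0$. The \emph{defect} of $\lambda$ at $c$ is the order of vanishing of $s_\lambda$ at $c$.

\begin{theorem} \label{second}
Let $W$ and $c$ be arbitrary.
\begin{enumerate}[(a)]
\item The standard module $M(\lambda)$ is irreducible if and only if no edge of $\Gamma_c$ begins at $\lambda$.
\item The blocks of $\OO_c$, and those of $\He_c$, are the connected components of $\Gamma_c$.
\item Characters in the same block have the same defect.
\end{enumerate}
\end{theorem}

For $G(r,1,n)$ the blocks were found by Lyle and Mathas \cite{LyMa}. Part (c) is due to Geck \cite{Gec} for Coxeter groups with equal parameters. Chlouveraki and Jacon \cite{ChJa} proved it for the cyclotomic Hecke algebras of $G(r,p,n)$, checked it in the exceptional cases whose blocks were known, and conjectured it in general.

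Our arguments do not use the classification or any known Schur element. For Coxeter groups they are therefore free of case analysis. For the other groups we quote the freeness of $\He$ and the existence of $\tau$, which are needed to define $s_\lambda$; the cited proofs of these facts do use the classification. A limitation of Theorem~\ref{main} is that the product involves cancellation.

Section 2 sets up notation. Sections 3 and 4 recall the Hecke algebra and the Cherednik algebra and state the results we quote. In Section 5 we compute the determinant of the contravariant form. Theorem~\ref{main} is proved in Section 6 and Theorem~\ref{second} in Section 7. Section 8 contains examples.

\section{Notation and preliminaries}

We use the same symbol for a representation of $W$ and its character, and $\la \cdot,\cdot \ra$ for the inner product of class functions. For a reflecting hyperplane $H$, let $W_H$ be its pointwise stabilizer, $e_H=|W_H|$, and $s_H \in W_H$ the element of determinant $e^{2\pi i/e_H}$ on $\hh$. For $s \in \Rf$ let $\alpha_s \in \hh^*$ be an equation for its hyperplane.

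Let $\cc$ be the space of parameters $c$. The functions
\begin{equation*}
c_{H,j}=\sum_{1 \neq s \in W_H} c_s \det(s)^j \quad \hbox{for $0 \leq j < e_H$}
\end{equation*}
depend only on the orbit of $H$, satisfy $\sum_j c_{H,j}=0$, and subject to these relations are coordinates on $\cc$. We call $c$ \emph{real} or \emph{rational} if all the $c_{H,j}$ are. Restricting $\lambda$ to the groups $W_H$ shows that the linear form $c \mapsto c_\lambda$ has rational coefficients in these coordinates. We call $\gamma \in \cc$ \emph{separating} if $\gamma_\lambda=\gamma_\mu$ only when $c_\lambda=c_\mu$ for all $c \in \cc$. The separating elements are the complement of finitely many hyperplanes.

Put $\psi^k(w)=\tr(w^k,\hh^*)$, so that $m_k(\lambda,\mu)=\la \psi^k \lambda,\mu \ra$. Writing $S^p$ and $\Lambda^p$ for the symmetric and exterior powers of $\hh^*$, Newton's identity is
\begin{equation} \label{newton}
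\psi^k=\sum_{p=0}^k (-1)^{p-1} p \, S^{k-p} \Lambda^p \quad \hbox{for $k>0$.}
\end{equation}
The integer $m_k(\lambda,\mu)$ depends only on $k$ mod $N$, and $m_0(\lambda,\mu)=0$ for $\lambda \neq \mu$. The average of $\psi^k$ over $k$ mod $N$ is $\fix$. Hence
\begin{equation} \label{sums}
\frac{1}{N} \sum_{k=0}^{N-1} m_k(\lambda,\mu)=\la \fix \cdot \lambda,\mu \ra \quad \text{and} \quad \sum_\mu m_k(\lambda,\mu) \mu(1)=n \lambda(1).
\end{equation}
Moreover $\sum_\mu m_k(\lambda,\mu)\mu(1)c_\mu=\sum_s c_s \psi^k(s)\lambda(s)$, whose average over $k$ is $(n-1)\lambda(1)c_\lambda$. Therefore
\begin{equation} \label{phase sum}
\sum_\mu \sum_{k=1}^{N-1} m_k(\lambda,\mu) \mu(1) (c_\lambda-c_\mu)=N \lambda(1) c_\lambda,
\end{equation}
the omitted terms with $k=0$ being zero.

Throughout, $R=\CC[[\epsilon]]$, $K$ is its fraction field, and $v$ is the valuation on $K$. For $R$-lattices $X$ and $Y$ in a finite dimensional $K$-vector space $V$ we put
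\begin{equation*}
[Y:X]=\dim_\CC Y/(X \cap Y)-\dim_\CC X/(X \cap Y).
\end{equation*}
Thus $[Y:gY]=v(\det g)$ for $g \in GL(V)$. We regard $\Hom_R(Y,X)$ as a lattice in $\End_K V$. For any third lattice $Z$,
\begin{equation} \label{hom index}
[\End_R Z:\Hom_R(Y,X)]=(\dim V) \, [Y:X].
\end{equation}

\section{Hecke algebras via monodromy.}

Let $\hh^{\mathrm{reg}}$ be the complement of the reflecting hyperplanes and $B=\pi_1(\hh^{\mathrm{reg}}/W)$. Let $\sigma_H \in B$ be a positively oriented generator of monodromy lifting $s_H$, and let $\tw \in B$ be the full twist, the class of the loop $\theta \mapsto e^{2\pi i \theta}x$. The generic Hecke algebra of \cite{BMR} is
\begin{equation*}
\He=\CC[u_{H,j}^{\pm 1}]B \Big/ \Big( \prod_{j=0}^{e_H-1} (\sigma_H-u_{H,j}) \Big),
\end{equation*}
where the indeterminate $u_{H,j}$ depends only on $j$ and the orbit of $H$.

The following theorem was conjectured in \cite{BMR} and \cite{BMM}. For Coxeter groups it is classical, with $\tau(T_w)=\delta_{w,1}$. For freeness in general see \cite{Eti}. The proof of the existence of $\tau$ was completed in \cite{CCPP}, and the value of $\tau(\tw)$ is in \cite{BMM}, section 2.

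\begin{theorem} \label{trace theorem}
The algebra $\He$ is free of rank $|W|$ over $\CC[u_{H,j}^{\pm 1}]$. It has a symmetrizing trace $\tau$, with $\tau(B) \subseteq \ZZ[u_{H,j}^{\pm 1}]$, which becomes the standard trace of $\CC W$ at $u_{H,j}=e^{2\pi i j/e_H}$ and satisfies
\begin{equation*}
\tau(b^{-1})|_{u \mapsto u^{-1}}=\tau(b \tw)/\tau(\tw) \quad \hbox{for $b \in B$,} \qquad \tau(\tw)=\pm \prod_{H,j} u_{H,j}.
\end{equation*}
\end{theorem}

Let $\He_c$ be the specialization of $\He$ at
\begin{equation} \label{hecke parameters}
u_{H,j}=\exp \left( 2\pi i (j-c_{H,j})/e_H \right).
\end{equation}
Up to rescaling the $\sigma_H$, every complex specialization has this form. The product $\prod_j u_{H,j}$ is independent of $c$, so $\tau(\tw)=1$ in $\He_c$.

The Knizhnik--Zamolodchikov equation for a function $F:\hh^{\mathrm{reg}} \to \lambda$ is
\begin{equation*}
dF=\sum_{s \in \Rf} c_s \frac{d\alpha_s}{\alpha_s} \, sF.
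\end{equation*}
If $b \in B$ is represented by a path from $x$ to $wx$, let $\rho_\lambda(b)$ be $w$ followed by parallel transport from $wx$ back to $x$. This defines a representation $\rho_\lambda$ of $\He_c$ on the vector space $\lambda$ (see \cite{BMR}), depending holomorphically on $c \in \cc$. It equals $\lambda$ at $c=0$, and $\rho_\lambda(\tw)=e^{-2\pi i c_\lambda}$. Let $\chi_\lambda$ be its character and put
\begin{equation} \label{schur entire}
s_\lambda(c)=\frac{1}{\lambda(1)} \sum_l \chi_\lambda(b_l) \chi_\lambda(b_l^\vee),
\end{equation}
where $b_l$ and $b_l^\vee$ are bases of $\He$ dual with respect to $\tau$. This is an entire function on $\cc$. The map $\He_c \to \prod_\lambda \End_\CC(\lambda)$ is an isomorphism at $c=0$, hence off a proper analytic subset of $\cc$. Wherever it is an isomorphism, \eqref{schur def} holds by the orthogonality relations (\cite{GePf}, chapter 7).

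Part (b) of the next lemma goes back to Opdam \cite{Opd}.

\begin{lemma} \label{analytic lemma}
\begin{enumerate}[(a)]
\item There is a constant $A$ with $|s_\lambda(c)| \leq e^{A(1+|c|)}$ for all $c \in \cc$.
\item There is a lattice $\Xi$ of rational parameters, spanning $\cc$, such that every $\chi_\lambda$ and $s_\lambda$ is invariant under translation by $\Xi$, and $\gamma_\lambda \in N\ZZ$ for all $\gamma \in \Xi$ and $\lambda \in \Irr W$.
\item For real $c$ near $0$ we have $s_\lambda(c)/\overline{s_\lambda(c)}=e^{-2\pi i c_\lambda}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The equation is linear in $c$, so Gronwall's inequality gives a bound as in (a) for $\rho_\lambda(b)$, for each $b \in B$. The elements $b_l$ and $b_l^\vee$ are combinations of elements of $B$ with coefficients in $\CC[u_{H,j}^{\pm 1}]$. This proves (a).

If $\gamma_{H,j} \in e_H \ZZ$ for all $H$ and $j$, then $\He_{c+\gamma}=\He_c$. For $c$ off a proper analytic subset, the characters $\chi_\lambda$ at $c+\gamma$ are therefore a permutation of the characters $\chi_\lambda$ at $c$. By analytic continuation one permutation works for all $c$. So the lattice of these $\gamma$ acts on the finite set $\Irr W$, and a suitable multiple of it satisfies (b).

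If $c$ is real then $|u_{H,j}|=1$, so the conjugate dual of $\rho_\lambda$ is again a representation of $\He_c$. For $c$ near $0$ it is isomorphic to $\rho_\lambda$ by continuity, that is, $\overline{\chi_\lambda(b^{-1})}=\chi_\lambda(b)$. Theorem~\ref{trace theorem} gives $\overline{\tau(b^{-1})}=\tau(b\tw)$, which by \eqref{schur def} reads
\begin{equation*}
\sum_\lambda \chi_\lambda(b)/\overline{s_\lambda}=\sum_\lambda e^{-2\pi i c_\lambda} \chi_\lambda(b)/s_\lambda.
\end{equation*}
Part (c) follows from the linear independence of the $\chi_\lambda$.
\end{proof}

\section{The rational Cherednik algebra of $W$.}

In this section the base ring is either $\CC$, with $c \in \cc$, or $R$, with $c=c^0+\epsilon c^1$ for some $c^0,c^1 \in \cc$. In the first case we put $c^0=c$. In the second, \eqref{hecke parameters} defines an $R$-algebra $\He_c$, and $\rho_\lambda$, $\chi_\lambda$ and $s_\lambda$ are given by their Taylor series in $\epsilon$. We suppress the extension of scalars from the notation.

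The \emph{rational Cherednik algebra} $\HH$ is generated by $S(\hh^*)$, $S(\hh)$ and $W$, with $W$ acting on $\hh$ and $\hh^*$ by conjugation, and with
\begin{equation} \label{relation}
yx-xy=x(y)-\sum_{s \in \Rf} c_s \, (x-s.x)(y) \, s \quad \hbox{for $x \in \hh^*$ and $y \in \hh$.}
\end{equation}
Category $\OO_c$ consists of the finitely generated $\HH$-modules on which $\hh$ is locally nilpotent. Let $x_1,\dots,x_n$ and $y_1,\dots,y_n$ be dual bases of $\hh^*$ and $\hh$. The \emph{standard module} $M(\lambda)=S(\hh^*) \otimes \lambda$ is induced from $\lambda$, with $\hh$ acting on $\lambda$ by zero. Explicitly,
\begin{equation*}
y.(f \otimes e)=\partial_y f \otimes e-\sum_{s \in \Rf} c_s \alpha_s(y) \frac{f-s.f}{\alpha_s} \otimes s.e.
\end{equation*}
It follows that on the degree $d$ piece $M(\lambda)^d=S^d \otimes \lambda$ we have
\begin{equation} \label{euler}
\sum_j x_j y_j-\sum_{s \in \Rf} c_s s=d-c_\lambda.
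\end{equation}
The left side is the \emph{Euler element}. Over $\CC$, the module $M(\lambda)$ has an irreducible head $L(\lambda)$, the classes $[M(\lambda)]$ are a basis of the Grothendieck group of $\OO_c$, and a class is determined by its $W$-character graded by the Euler element.

The \emph{costandard module} $\nabla(\lambda)$ is the graded module coinduced from $\lambda$, with $\hh^*$ acting on $\lambda$ by zero. It satisfies
\begin{equation} \label{adjunction}
\Hom_\HH(M,\nabla(\lambda))=\Hom_W(M/\hh^* M,\lambda) \quad \hbox{for $M \in \OO_c$.}
\end{equation}
We identify $\nabla(\lambda)$ with $S(\hh^*) \otimes \lambda$ so that $y \in \hh$ acts by $\partial_y$. The homomorphism $\eta:M(\lambda) \to \nabla(\lambda)$ which is the identity in degree $0$ is then
\begin{equation*}
\eta(f)=\sum_{\beta \in \ZZ_{\geq 0}^n} \frac{x^\beta}{\beta !} \otimes (y^\beta.f)(0).
\end{equation*}
In each degree it is polynomial in $c$ and is the identity at $c=0$. For real $c$ the contravariant form is $\la f,g \ra_c=\la \eta f,g \ra_0$. Over $\CC$ the image of $\eta$ is $L(\lambda)$.

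The following is proved in \cite{GGOR} and, over a complete local base, in section 5 of \cite{Rou}. The functor $\Hom_\HH(P,-)$ in (b) is the Knizhnik--Zamolodchikov functor.

\begin{theorem} \label{KZ theorem}
\begin{enumerate}[(a)]
\item $\OO_c$ is a highest weight category with standard objects $M(\lambda)$ and costandard objects $\nabla(\lambda)$, for the order in which $\lambda>\mu$ if $c^0_\lambda-c^0_\mu \in \ZZ_{>0}$.
\item There is a projective object $P$ of $\OO_c$ and an isomorphism $\He_c \cong \End_\HH(P)^{\mathrm{op}}$ under which $\Hom_\HH(P,M(\lambda))$ is the representation $\rho_\lambda$.
\item Over $\CC$, the functor $\Hom_\HH(P,-)$ induces a bijection from the blocks of $\OO_c$ to the blocks of $\He_c$.
\end{enumerate}
\end{theorem}

We view blocks as subsets of $\Irr W$ by means of the modules $M(\lambda)$ and $\rho_\lambda$.

On $M(\lambda) \otimes \Lambda^\bullet$ define $W$-equivariant operators
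\begin{equation*}
\delta=\sum_j y_j \otimes \xi_j \quad \text{and} \quad \partial=\sum_j x_j \otimes \iota_j,
\end{equation*}
where $\xi_j$ is exterior multiplication by $x_j$ and $\iota_j$ is contraction with $y_j$. They satisfy $\delta^2=\partial^2=0$. The next identity is well known; for the polynomial representation it is in \cite{DuOp}, section 2.

\begin{lemma} \label{homotopy}
On the $\mu$-isotypic component of $M(\lambda)^{k-p} \otimes \Lambda^p$, the operator $\delta \partial+\partial \delta$ is the scalar $k-c_\lambda+c_\mu$.
\end{lemma}
\begin{proof}
We have $\delta \partial+\partial \delta=\sum_j x_jy_j \otimes 1+\sum_{j,l} [y_j,x_l] \otimes \xi_j \iota_l$. For a reflection $s$, the endomorphism $1-s$ of $\hh^*$ has rank one, so the derivation of $\Lambda^\bullet$ extending it is the operator $1-s$ on $\Lambda^\bullet$. By \eqref{relation} the second sum is therefore $p-\sum_s c_s \, s \otimes (1-s)$. Adding \eqref{euler} gives $k-c_\lambda+\sum_s c_s \, s \otimes s$, and the last term acts on the $\mu$-isotypic component by $c_\mu$.
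\end{proof}

\section{Norm formula} \label{norm section}

The operator $\partial$ is exact on the standard module and $\delta$ is exact on the costandard module. Together with Lemma~\ref{homotopy}, this determines the index of one module in the other. Euler characteristics of torsion modules are used in a similar spirit by Andersen and Kulkarni \cite{AnKu} to prove sum formulas for algebraic groups.

\begin{lemma} \label{torsion lemma}
Let $V=\bigoplus V^p$ be a finite dimensional graded $K$-vector space with differentials $\delta$ of degree $1$ and $\partial$ of degree $-1$, such that $\delta \partial+\partial \delta$ is a non-zero scalar $a$. Let $X^p$ and $Y^p$ be lattices in $V^p$ such that $(X^\bullet,\partial)$ and $(Y^\bullet,\delta)$ are exact complexes. Then
\begin{equation*}
\sum_p (-1)^p [Y^p:X^p]=v(a) \sum_p (-1)^{p-1} p \dim V^p.
\end{equation*}
\end{lemma}
\begin{proof}
Since $a \neq 0$ we have $V^p=E^p \oplus F^p$, where $E=\ker \partial$ and $F=\ker \delta$. The maps $\delta:E^p \to F^{p+1}$ and $\partial:F^{p+1} \to E^p$ are isomorphisms with composite $a$. Let $\pr_E$ and $\pr_F$ be the projections and put
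\begin{equation*}
\alpha_p=[\pr_E Y^p:X^p \cap E^p], \quad \beta_p=[Y^p \cap F^p:\pr_F X^p], \quad \text{and} \quad e_p=\dim E^p.
\end{equation*}
The lattice $X^p$ has the same top exterior power as $(X^p \cap E^p) \oplus \pr_F X^p$, and $Y^p$ has the same as $\pr_E Y^p \oplus (Y^p \cap F^p)$. Hence $[Y^p:X^p]=\alpha_p+\beta_p$.

By exactness, $\partial$ maps $\pr_F X^{p+1}$ onto $X^p \cap E^p$, and maps $Y^{p+1} \cap F^{p+1}=\delta(\pr_E Y^p)$ onto $a \pr_E Y^p$. Thus $\beta_{p+1}=\alpha_p-v(a)e_p$, and
\begin{equation*}
\sum_p (-1)^p [Y^p:X^p]=v(a) \sum_p (-1)^p e_p.
\end{equation*}
Since $\dim V^p=e_p+e_{p-1}$, the last sum equals $\sum_p (-1)^{p-1} p \dim V^p$.
\end{proof}

Now let $c=c^0+\epsilon c^1$ with $c^1$ separating. For $k>0$ the element $k-c_\lambda+c_\mu$ of $R$ is non-zero. Its valuation is $1$ if $c^0_\lambda-c^0_\mu=k$ and is $0$ otherwise. By \eqref{euler}, no non-zero element of $M(\lambda)$ of positive degree is killed by $\hh$, so $\eta$ is injective. Put
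\begin{equation*}
C(\lambda)=\nabla(\lambda)/\eta M(\lambda).
\end{equation*}
Each graded piece of $C(\lambda)$ is a torsion $R$-module, and $C(\lambda)$ is finitely generated over $\HH$, so it is killed by a power of $\epsilon$. Let $[C(\lambda)]$ be the sum of the classes of the modules $\epsilon^j C(\lambda)/\epsilon^{j+1} C(\lambda)$ in the Grothendieck group of $\OO_{c^0}$. It is the class which appears in a Jantzen sum formula.

\begin{theorem} \label{sum formula}
In the Grothendieck group of $\OO_{c^0}$,
\begin{equation*}
[C(\lambda)]=\sum_{\mu \,:\, c^0_\lambda-c^0_\mu \in \ZZ_{>0}} m_{c^0_\lambda-c^0_\mu}(\lambda,\mu) \, [M(\mu)].
\end{equation*}
\end{theorem}
\begin{proof}
Fix $k>0$ and $\mu \in \Irr W$, and use $\eta$ to regard
\begin{equation*}
X^p=\Hom_W(\mu,M(\lambda)^{k-p} \otimes \Lambda^p) \quad \text{and} \quad Y^p=\Hom_W(\mu,\nabla(\lambda)^{k-p} \otimes \Lambda^p)
\end{equation*}
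as lattices in the same vector space. The complex $(X^\bullet,\partial)$ is a summand of a Koszul complex and $(Y^\bullet,\delta)$ is a summand of a polynomial de Rham complex. Both are exact because $k>0$. Lemmas~\ref{homotopy} and \ref{torsion lemma}, together with \eqref{newton}, give
\begin{equation*}
\sum_p (-1)^p \la C(\lambda)^{k-p} \otimes \Lambda^p,\mu \ra=v(k-c_\lambda+c_\mu) \, m_k(\lambda,\mu),
\end{equation*}
where $C(\lambda)^d$ is viewed as a finite dimensional complex representation of $W$. Since $C(\lambda)^0=0$ and the inverse of $\sum (-z)^p \Lambda^p$ is $\sum z^p S^p$, we obtain
\begin{equation} \label{graded sum}
C(\lambda)^d=\sum_{k=1}^d \sum_\mu v(k-c_\lambda+c_\mu) \, m_k(\lambda,\mu) \, S^{d-k} \otimes \mu
\end{equation}
as virtual characters. In a non-zero term $k=c^0_\lambda-c^0_\mu$, so modulo $\epsilon$ the Euler element has the same eigenvalue on $C(\lambda)^d$ as on $M(\mu)^{d-k}$. The two sides of the theorem therefore have the same graded character.
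\end{proof}

\begin{corollary} \label{determinant}
For $c \in \cc$, the determinant of $\eta$ on $M(\lambda)^d$ is
\begin{equation*}
D_d(\lambda,c)=\prod_{k=1}^d \ \prod_{\mu \in \Irr W} \left( 1-\frac{c_\lambda-c_\mu}{k} \right)^{m_k(\lambda,\mu) \mu(1) \dim S^{d-k}}.
\end{equation*}
\end{corollary}
\begin{proof}
The valuation of $D_d(\lambda,c^0+\epsilon c^1)$ is $\dim_\CC C(\lambda)^d$. By \eqref{graded sum}, the two sides have the same order at every point of $\cc$ in every separating direction. So these rational functions have the same divisor, and both equal $1$ at $c=0$.
\end{proof}

\begin{remark}
For $W=G(r,1,n)$ the orthogonal basis of \cite{Gri} is unitriangular with respect to a basis independent of $c$. Hence $D_d(\lambda,c)$ is the product of the norms in degree $d$ given by Theorem 6.1 of that paper, each divided by its value at $c=0$.
\end{remark}

\section{Schur elements}

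We keep $c=c^0+\epsilon c^1$ with $c^1$ separating. With $P$ as in Theorem~\ref{KZ theorem}, put
\begin{equation*}
X_\lambda=\Hom_\HH(P,M(\lambda)) \quad \text{and} \quad Y_\lambda=\Hom_\HH(P,\nabla(\lambda)).
\end{equation*}
By means of $\eta$ these are lattices $X_\lambda \subseteq Y_\lambda$ in a $K$-vector space $V_\lambda$ of dimension $\lambda(1)$, on which $\He_c$ acts with character $\chi_\lambda$. The functor $\Hom_\HH(P,-)$ is exact and takes $M(\mu)/\epsilon M(\mu)$ to a space of dimension $\mu(1)$. So Theorem~\ref{sum formula} gives
\begin{equation} \label{KZ index}
[Y_\lambda:X_\lambda]=\sum_{\mu \,:\, c^0_\lambda-c^0_\mu \in \ZZ_{>0}} m_{c^0_\lambda-c^0_\mu}(\lambda,\mu) \, \mu(1).
\end{equation}

Call an enumeration $\lambda_1,\lambda_2,\dots$ of $\Irr W$ \emph{adapted} to $c^0$ if $c^0_{\lambda_j}-c^0_{\lambda_l} \in \ZZ_{>0}$ implies $j<l$. Given an enumeration we abbreviate $V_{\lambda_j}$ to $V_j$, and so on. The next lemma locates the lattices $X_\lambda$ and $Y_\lambda$ inside the Hecke algebra.

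\begin{lemma} \label{layer lemma}
We have $K \otimes_R \He_c=\bigoplus_\lambda \End_K V_\lambda$. For an enumeration adapted to $c^0$, the image of
\begin{equation*}
\He_c \cap \bigoplus_{l \leq j} \End_K V_l
\end{equation*}
under the projection to $\End_K V_j$ is $\Hom_R(Y_j,X_j)$.
\end{lemma}
\begin{proof}
By part (a) of Theorem~\ref{KZ theorem}, $P$ has a filtration $0=P_0 \subseteq P_1 \subseteq \cdots$ with $P_j/P_{j-1}=M(\lambda_j) \otimes_R U_j$ for free $R$-modules $U_j$. The filtration splits over $S(\hh^*)$, so the $\lambda_j$-isotypic component of $P/\hh^*P$ is $\lambda_j \otimes U_j$. By \eqref{adjunction}, every $f \in Y_j$ vanishes on $P_{j-1}$ and induces a map $\eta \otimes u_f$ on $P_j/P_{j-1}$, and $f \mapsto u_f$ is an isomorphism of $Y_j$ onto $U_j^*$.

Since $\eta$ is injective, $P_j$ is the common kernel of all $f \in Y_l$ with $l>j$. An endomorphism $h$ of $P$ acts on $Y_l$ by $f \mapsto f \circ h$. So $h$ acts by zero on all $V_l$ with $l>j$ if and only if $h(P) \subseteq P_j$. Taking $j=0$ and comparing dimensions proves the first assertion, and the intersection in the lemma is $\Hom_\HH(P,P_j)$.

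Because $P$ is projective, $\Hom_\HH(P,P_j)$ maps onto $\Hom_\HH(P,P_j/P_{j-1})=X_j \otimes_R U_j$. If $\bar h$ is the image of $h$, then $f \circ h=(1 \otimes u_f)(\bar h) \in X_j$ for $f \in Y_j$. The operators on $V_j$ obtained in this way are exactly the elements of $X_j \otimes_R Y_j^*=\Hom_R(Y_j,X_j)$.
\end{proof}

Translation by the lattice $\Xi$ of Lemma~\ref{analytic lemma} does not change the Hecke algebra, but it can reverse the highest weight order. This gives two filtrations of $\He_c$, which are dual under $\tau$. For $G(r,1,n)$ the proposition below is analogous to the identity ``degree plus codegree equals defect'' of Brundan, Kleshchev and Wang \cite{BKW}.

\begin{proposition} \label{order proposition}
The order of vanishing of $s_\lambda$ at $c^0 \in \cc$ is
\begin{equation*}
d_\lambda(c^0)=\frac{1}{\lambda(1)} \sum_{\mu \,:\, c^0_\lambda-c^0_\mu \in \ZZ \setminus \{0\}} m_{c^0_\lambda-c^0_\mu}(\lambda,\mu) \, \mu(1).
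\end{equation*}
More precisely, $v(s_\lambda(c^0+\epsilon c^1))=d_\lambda(c^0)$ for every separating $c^1$.
\end{proposition}
\begin{proof}
Choose a separating $\gamma \in \Xi$ so large that $|\gamma_\mu-\gamma_\nu|>|c^0_\mu-c^0_\nu|$ whenever $\gamma_\mu \neq \gamma_\nu$. Enumerate $\Irr W$ so that $\gamma_{\lambda_1} \geq \gamma_{\lambda_2} \geq \cdots$, and let $\lambda=\lambda_j$. This enumeration is adapted to $c^0+\gamma$, and its reverse is adapted to $c^0-\gamma$.

Let $X^\pm \subseteq Y^\pm$ be the lattices attached to $\lambda$ at the parameters $c \pm \gamma$. We have $\He_{c \pm \gamma}=\He_c$, with the same characters $\chi_\mu$, so we may regard all four as lattices in $V_j$. Let
\begin{equation*}
I^+=\He_c \cap \bigoplus_{l \leq j} \End_K V_l \quad \text{and} \quad I^-=\He_c \cap \bigoplus_{l \geq j} \End_K V_l.
\end{equation*}
By Lemma~\ref{layer lemma} the projection of $I^\pm$ to $\End_K V_j$ is $J^\pm=\Hom_R(Y^\pm,X^\pm)$.

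We claim that $J^+$ and $J^-$ are dual lattices for the form $(g,h) \mapsto \tr(gh)/s_\lambda$. For $g \in I^+$ and $h \in I^-$ the product $gh$ lies in $\End_K V_j$, so $\chi_\lambda(gh)/s_\lambda=\tau(gh) \in R$. Conversely, take an $R$-linear function $J^+ \to R$ and pull it back to $I^+$. It extends to $\He_c$, because $I^+$ is a direct summand of the $R$-module $\He_c$. As $\tau$ is symmetrizing, the extension is $g \mapsto \tau(gh)$ for some $h \in \He_c$. It vanishes on $\bigoplus_{l<j} \End_K V_l$, so $h \in I^-$. This proves the claim.

The dual of $\Hom_R(Y^+,X^+)$ for the form $\tr(gh)$ is $\Hom_R(X^+,Y^+)$. Therefore
\begin{equation*}
\Hom_R(Y^-,X^-)=s_\lambda \Hom_R(X^+,Y^+).
\end{equation*}
By \eqref{hom index}, $\lambda(1)[Y^-:X^-]=\lambda(1)^2 v(s_\lambda)-\lambda(1)[Y^+:X^+]$, that is,
\begin{equation} \label{key}
\lambda(1) \, v(s_\lambda)=[Y^+:X^+]+[Y^-:X^-].
\end{equation}

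We evaluate the right side by \eqref{KZ index} at $c^0+\gamma$ and $c^0-\gamma$. A character $\mu$ can contribute only if $k=c^0_\lambda-c^0_\mu$ is an integer and $\gamma_\lambda \neq \gamma_\mu$. In that case exactly one of the integers $k \pm (\gamma_\lambda-\gamma_\mu)$ is positive, and it is congruent to $k$ mod $N$. So $\mu$ contributes $m_k(\lambda,\mu)\mu(1)$, which is zero if $k=0$. Finally, $k \neq 0$ implies $\gamma_\lambda \neq \gamma_\mu$ because $\gamma$ is separating. Thus $v(s_\lambda)=d_\lambda(c^0)$. The order of vanishing at $c^0$ is the order in a generic direction, so the first assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let
\begin{equation*}
F=\prod_\mu \prod_{k=1}^{N-1} \left( \frac{1-\zeta^k Q_\lambda/Q_\mu}{1-\zeta^k} \right)^{m_k(\lambda,\mu)\mu(1)},
\end{equation*}
and write $F=F_+/F_-$ according to the signs of the exponents. The function $1-\zeta^k Q_\lambda/Q_\mu$ vanishes exactly where $c_\lambda-c_\mu \in k+N\ZZ$, and it vanishes there to order one. The terms of $d_\lambda(c^0)$ with $c^0_\lambda-c^0_\mu \in N\ZZ$ are zero. So by Proposition~\ref{order proposition}, the entire functions $s_\lambda^{\lambda(1)} F_-$ and $F_+$ have the same order at every point, and hence the same divisor. Thus
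\begin{equation*}
s_\lambda^{\lambda(1)}=\left( |W|/\lambda(1) \right)^{\lambda(1)} e^g F
\end{equation*}
for an entire function $g$ with $g(0)=0$. It remains to show that $g=0$.

By part (a) of Lemma~\ref{analytic lemma} and Hadamard's factorization theorem, $g$ is linear on each line through $0$. Hence $g$ is linear. By part (b), $s_\lambda$ and $F$ are invariant under $\Xi$. So $g(\Xi) \subseteq 2\pi i\ZZ$, and $g$ is purely imaginary on real parameters. For real $c$ near $0$, the quotient of $(1-\zeta^k Q_\lambda/Q_\mu)/(1-\zeta^k)$ by its complex conjugate is $Q_\lambda/Q_\mu$. Then \eqref{phase sum} gives
\begin{equation*}
F/\overline{F}=e^{-2\pi i \lambda(1) c_\lambda}.
\end{equation*}
Comparison with part (c) of Lemma~\ref{analytic lemma} shows that $e^{2g}=1$ for these $c$. Therefore $g=0$.
\end{proof}

Let $L \in \cc$ be real. For $q>0$ put $c=(i \log q/2\pi) L$, so that $u_{H,j}=e^{2\pi i j/e_H} q^{L_{H,j}/e_H}$. For a Coxeter group this is the specialization $q_s=q^{L_s}$.

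\begin{corollary} \label{a function}
As $q \to 0$ we have $|s_\lambda| \sim f_\lambda q^{-a_\lambda}$, where $a_\lambda$ is given by \eqref{a formula} and
\begin{equation*}
f_\lambda=\frac{|W|}{\lambda(1) N^n} \prod_{\mu \,:\, L_\mu=L_\lambda} \ \prod_{k=1}^{N-1} |1-\zeta^k|^{m_k(\lambda,\mu)\mu(1)/\lambda(1)}.
\end{equation*}
\end{corollary}
\begin{proof}
Here $Q_\lambda/Q_\mu=q^{(L_\lambda-L_\mu)/N}$. So $|1-\zeta^k Q_\lambda/Q_\mu|$ tends to $1$ if $L_\mu<L_\lambda$, is constant if $L_\mu=L_\lambda$, and is asymptotic to $q^{(L_\lambda-L_\mu)/N}$ if $L_\mu>L_\lambda$. The first identity in \eqref{sums} now gives the exponent of $q$. The second, with $\prod_{k=1}^{N-1}(1-\zeta^k)=N$, shows that the denominators in Theorem~\ref{main} contribute $N^n$.
\end{proof}

As a second application, the Schur element is a limiting geometric mean of norms. Define $c^\dagger \in \cc$ by $c^\dagger_s=-c_{s^{-1}}$.

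\begin{corollary}
For $c$ near $0$, with the roots normalized to be $1$ at $c=0$,
\begin{equation*}
s_\lambda(c)=\frac{|W|}{\lambda(1)} e^{-\pi i c_\lambda} \lim_{d \to \infty} \left( D_d(\lambda,c) D_d(\overline{\lambda},c^\dagger) \right)^{1/\dim M(\lambda)^d}.
\end{equation*}
\end{corollary}
\begin{proof}
For $k \neq 0$ put $b_k=\lambda(1)^{-1}\sum_\mu m_k(\lambda,\mu) \mu(1) \log(1-(c_\lambda-c_\mu)/k)$. We have $c^\dagger_{\overline{\mu}}=-c_\mu$ and $m_k(\overline{\lambda},\overline{\mu})=m_{-k}(\lambda,\mu)$. By Corollary~\ref{determinant}, the logarithm of the $d$th term of the sequence is
\begin{equation*}
\sum_{k=1}^d \frac{\dim S^{d-k}}{\dim S^d} (b_k+b_{-k}),
\end{equation*}
a Ces\`aro mean of order $n-1$ of the series $\sum_{k>0} (b_k+b_{-k})$. Group the terms by residue mod $N$ and apply Euler's product for the sine. The series converges, and so do its means, to the logarithm of
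\begin{equation*}
\prod_\mu \prod_{k=1}^{N-1} \left( \frac{\sin(\pi(k-c_\lambda+c_\mu)/N)}{\sin(\pi k/N)} \right)^{m_k(\lambda,\mu)\mu(1)/\lambda(1)}.
\end{equation*}
By \eqref{phase sum} this is $e^{\pi i c_\lambda}$ times the double product in Theorem~\ref{main}.
\end{proof}

\section{The graph $\Gamma_c$, blocks and defects}

We prove Theorem~\ref{second} at a parameter $c^0 \in \cc$. The passage from a sum formula to blocks follows the pattern of \cite{LyMa}.

\begin{proof}[Proof of parts (a) and (b) of Theorem~\ref{second}]
Choose a separating $c^1$. The module $C(\lambda)/\epsilon C(\lambda)$ is the object $\nabla(\lambda)/L(\lambda)$ of $\OO_{c^0}$, and each $\epsilon^j C(\lambda)/\epsilon^{j+1}C(\lambda)$ is a quotient of it. Since $[\nabla(\lambda)]=[M(\lambda)]$, the irreducible modules occurring in $[C(\lambda)]$ are exactly the composition factors of $M(\lambda)$ other than $L(\lambda)$. By Theorem~\ref{sum formula}, the standard modules occurring in $[C(\lambda)]$ are exactly the $M(\mu)$ with $\lambda \to \mu$. Part (a) follows.

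The class $[C(\lambda)]$ belongs to the block of $\lambda$, so $\lambda \to \mu$ implies that $\mu$ is in this block. Conversely, let $L(\nu)$ be a composition factor of $M(\lambda)$ with $\nu \neq \lambda$. It occurs in $[C(\lambda)]$, hence in some $M(\mu)$ with $\lambda \to \mu$. By induction on the highest weight order, there is a path from $\lambda$ to $\nu$. The blocks of $\OO_{c^0}$ are generated by the composition factors of the standard and costandard modules, so they are the components of $\Gamma_{c^0}$. Part (c) of Theorem~\ref{KZ theorem} transfers this to $\He_{c^0}$.
\end{proof}

For part (c) we use that the algebra in part (b) of Theorem~\ref{KZ theorem} has two $\overline{\QQ}$-structures, whose deformation parameters differ by the transcendental factor $2\pi i$. Producing automorphisms from such a comparison is an idea familiar from the theory of associators \cite{Dri}.

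\begin{lemma} \label{automorphism lemma}
Suppose that $c^0$ and $c^1$ are rational, and let $c=c^0+\epsilon c^1$. Then $\He_c$ has a $\CC$-algebra automorphism whose restriction to $R$ is $f(\epsilon) \mapsto f(2\epsilon)$.
\end{lemma}
\begin{proof}
Choose an automorphism $\sigma$ of $\CC$ fixing $\overline{\QQ}$ and taking $\pi$ to $2\pi$. Put $t=2\pi i \epsilon$. Let $\sigma_1$ and $\sigma_2$ be the automorphisms of $R$ which apply $\sigma$ to the coefficients of a power series in $\epsilon$ and in $t$, respectively.

The representations of $W$ are defined over $\overline{\QQ}$, and $c_s \in \overline{\QQ}[\epsilon]$. So $\sigma_1$ extends to $\HH$, and twisting by it preserves $\OO_c$ and the isomorphism class of each $M(\lambda)$. A projective object of a highest weight category is determined by its standard multiplicities. Thus $P$ is isomorphic to its twist, and $\sigma_1$ extends to a ring automorphism of $\End_\HH(P)^{\mathrm{op}}=\He_c$.

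On the other hand, each $u_{H,j}$ is a root of unity times the exponential of a rational multiple of $t$, so it is fixed by $\sigma_2$. Thus $\sigma_2$ extends to a ring automorphism of $\He_c$ fixing $B$. The composite $\sigma_2^{-1}\sigma_1$ is $\CC$-linear, continuous on $R$, and takes $t$ to $2t$.
\end{proof}

\begin{proof}[Proof of part (c) of Theorem~\ref{second}]
The graph $\Gamma_{c^0}$ and the defects $d_\lambda(c^0)$ depend only on which of the hyperplanes $c_\mu-c_\nu=k$, for $k \in \ZZ$, contain $c^0$. These hyperplanes are rational and locally finite, so we may assume that $c^0$ is rational. Choose $c^1$ rational and separating.

The automorphism of Lemma~\ref{automorphism lemma} permutes the simple factors of $K \otimes_R \He_c$. Let $\phi$ be its $l$th power, with $l>0$ chosen so that $\phi$ preserves each factor. Then $\phi^{-1} \circ \chi_\lambda \circ \phi=\chi_\lambda$, and
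\begin{equation*}
\phi^{-1} \circ \tau \circ \phi=\sum_\lambda \chi_\lambda/\phi^{-1}(s_\lambda)
\end{equation*}
is an $R$-linear trace $\He_c \to R$. Since $\tau$ is symmetrizing, this trace is $h \mapsto \tau(zh)$ for a central element $z \in \He_c$. By Proposition~\ref{order proposition}, $z$ acts in $\rho_\lambda$ by the scalar
\begin{equation*}
s_\lambda/\phi^{-1}(s_\lambda) \equiv 2^{\, l \, d_\lambda(c^0)} \quad \text{mod} \ \epsilon.
\end{equation*}
The image of $z$ in $\He_{c^0}$ is central, so it has a single eigenvalue on each block. Hence $d_\lambda(c^0)$ is constant on blocks.
\end{proof}

\begin{remark}
In \cite{ChJa} the defect is the order of vanishing of $s_\lambda$ along a line $c=xL$, with $L$ rational but not necessarily separating. On this line the factors in Theorem~\ref{main} with $L_\mu=L_\lambda$ are equal to $1$, and the others have simple zeros. So this order is $d_\lambda(c)$, and part (c) of Theorem~\ref{second} contains their conjecture.
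\end{remark}

\section{Examples}

The calculations below can be done by hand, and agree with the known values.

\subsection{$G(2,1,2)$}
Let $q_1$ and $q_2$ be the two parameters, $\rho$ the reflection character, and $\varepsilon_j$ the linear character equal to $-1$ on the $j$th class of reflections only. Here $N=4$,
\begin{equation*}
\psi^1=\psi^3=\rho, \quad \text{and} \quad \psi^2=1+\varepsilon_1+\varepsilon_2-\varepsilon_1\varepsilon_2.
\end{equation*}
For $\mu=\rho,\varepsilon_1,\varepsilon_2,\varepsilon_1\varepsilon_2$ the ratio $Q_{\mathrm{triv}}/Q_\mu$ is $(q_1q_2)^{1/2}$, $q_1$, $q_2$, $q_1q_2$. Theorem~\ref{main} gives the Poincar\'e polynomial
\begin{equation*}
s_{\mathrm{triv}}=(1+q_1q_2)^2 \, \frac{(1+q_1)(1+q_2)}{1+q_1q_2}.
\end{equation*}
Since $\rho^2$ is the sum of the four linear characters and $\psi^2 \rho=2\rho$, it also gives
\begin{equation*}
s_\rho^2=(1+q_1q_2)(1+q_1/q_2)(1+q_2/q_1)(1+1/(q_1q_2)).
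\end{equation*}
Thus $s_\rho=(q_1+q_2)(1+q_1q_2)/(q_1q_2)$.

\subsection{$G_4$}
This group has order $24$, $N=12$, and one orbit of four hyperplanes, with $e_H=3$. Put $\omega=e^{2\pi i/3}$ and $z_j=\omega^{-j}u_j$, so that $z_0z_1z_2=1$. The irreducible characters are the powers of $\varepsilon=\det$, three characters $\rho_j$ of degree $2$, labeled so that $\omega^j$ is not an eigenvalue of $s_H$ in $\rho_j$, and a character $\theta$ of degree $3$. We have $Q_{\varepsilon^j}=z_j$, $Q_{\rho_j}=z_j^{-1/2}$, $Q_\theta=1$, and
\begin{gather*}
\psi^1=\psi^7=\rho_1, \qquad \psi^5=\psi^{11}=\rho_2, \qquad \psi^3=\psi^9=\rho_1+\rho_2-\rho_0, \\
\psi^2=\theta-\varepsilon^2, \quad \psi^{10}=\theta-\varepsilon, \quad \psi^6=\theta+1-\varepsilon-\varepsilon^2, \quad \psi^4=1+\varepsilon^2, \quad \psi^8=1+\varepsilon.
\end{gather*}
For $\lambda=\mathrm{triv}$, and up to constants, $\theta$ contributes $(1+z_0^3)^3$ and $\rho_0$ contributes $(1+z_0^3)^{-2}$. The characters $\rho_2$ and $\varepsilon$ together contribute $(1-y)(1+\omega y)(1+\omega^2 y)$ with $y=u_0/u_1$, and $\rho_1$ and $\varepsilon^2$ do the same with $y=u_0/u_2$. Hence
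\begin{equation*}
s_{\mathrm{triv}}=\left( 1+\frac{u_0^2}{u_1u_2} \right) \prod_{j=1}^2 \left( 1-\frac{u_0}{u_j} \right) \left( 1-\frac{u_0}{u_j}+\frac{u_0^2}{u_j^2} \right).
\end{equation*}

\subsection{$H_3$}
Take $L_s=1$, so that $L_\mu=15\mu(s)/\mu(1)$ for a reflection $s$. The characters with $L_\mu>0$ have degrees $1,3,3,5$, with $\mu(s)=1$ and $L_\mu=15,5,5,3$. If $\lambda$ and $\mu$ have different restrictions to the rotation subgroup, then
\begin{equation*}
\la \fix \cdot \lambda,\mu \ra=\frac{\lambda(1)\mu(1)}{60}+\frac{\lambda(s)\mu(s)}{4}.
\end{equation*}
For the characters of degrees $3$ and $5$ just listed, and for those of degree $4$, formula \eqref{a formula} gives respectively
\begin{equation*}
a_\lambda=\tfrac{1}{3} \cdot 3=1, \qquad a_\lambda=\tfrac{1}{5}(4+3+3)=2, \qquad \text{and} \qquad a_\lambda=\tfrac{1}{4}(1+3+3+5)=3.
\end{equation*}

\end{document}
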